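\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\tSym}{\widetilde{\mathfrak{S}}}
\newcommand{\tAlt}{\widetilde{\mathcal{A}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\lambda}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Cl}{\operatorname{Cl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Decomposition numbers for the double covering groups]
{Decomposition numbers for the double covering groups of the symmetric and
alternating groups from those of the symmetric groups}
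\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20C30, 20C25; Secondary 20C20, 17B10}

\begin{document}

\begin{abstract}
In this paper, by deforming the queer supergroup into a Clifford algebra, we
show that, in any odd characteristic, every typical column of a spin
decomposition matrix is a column of the decomposition matrix of a smaller
symmetric group.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $p$ be an odd prime and $k$ be an algebraically closed field of
characteristic $p$. A partition $\mu$ is \emph{$p$-strict} if all its repeated
parts are divisible by $p$. It is then \emph{restricted} if, for all $i$, one
has $\mu_i-\mu_{i+1}\leq p$, with strict inequality when $p$ divides $\mu_i$.
The simple spin supermodules of the double covering group $\tSym_n$ of $\Sym_n$
are, over $\C$, the $S(\la)$ for $\la$ a bar partition of $n$ (a partition with
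distinct parts) and, over $k$, the $D(\mu)$ for $\mu$ a restricted $p$-strict
partition of $n$; see~\cite{BK1}. The multiplicities $[S(\la):D(\mu)]$ form the
\emph{spin decomposition matrix}.

For partitions $\alpha$ and $\beta$ of $m$, let $d_{\alpha\beta}$ be the
corresponding decomposition number of a general linear group over $k$. The
columns for which $\beta$ is $p$-restricted (that is, $\beta_i-\beta_{i+1}<p$
for all $i$) form the decomposition matrix of $\Sym_m$.

Brunat and Gramain~\cite{BG} constructed $p$-basic sets for $\tSym_n$ and
$\tAlt_n$, as a step towards the decomposition matrix. They also put forward,
under the name of Olsson's Principle, the expectation that results on symmetric
groups have spin analogues. The spin decomposition numbers themselves are known
in special situations, such as the two basic spin characters~\cite{Wales},
blocks of weight one~\cite{Muller} and RoCK blocks with abelian defect
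groups~\cite{FKM}; see also~\cite{Kl} for general RoCK blocks.

Leclerc and Thibon~\cite{LT} predicted that, when $n$ is small with respect to
$p^2$, these numbers are governed by a canonical basis of type $A_{p-1}^{(2)}$.
Computations of Tsuchioka show that this basis can have negative coefficients,
so the prediction cannot hold in general. Fayers~\cite{Fay} identified a family
of its coefficients with coefficients of untwisted type $A$. Our main result
compares the actual decomposition numbers, with no restriction on $p$, $n$ or
the defect.

We call a sequence $\mu=(\mu_1,\ldots,\mu_N)$ of integers \emph{typical} if
$\mu_i+\mu_j$ is prime to $p$ for all $i\leq j$. For a partition, this refers to
the sequence of its non-zero parts. We set $\delta=(N,N-1,\ldots,1)$.

\begin{theorem}
\label{thm:main}
Let $\mu$ be a restricted $p$-strict partition of $n$ with exactly $N$ parts.
\begin{enumerate}[(i)]
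\item There are non-negative integers $a_{\nu\mu}$, indexed by the bar
partitions $\nu$ of $n$ with $N$ parts, such that
$$[S(\la):D(\mu)]=\sum_{\nu}d_{\la-\delta,\,\nu-\delta}\,a_{\nu\mu}$$
for every bar partition $\la$ of $n$ with $N$ parts. If $\mu$ is a bar
partition, then $a_{\mu\mu}\geq1$, so that
$[S(\la):D(\mu)]\geq d_{\la-\delta,\,\mu-\delta}$.
\item If $\mu$ is typical, then, for every bar partition $\la$ of $n$,
$$[S(\la):D(\mu)]=
\begin{cases}
d_{\la-\delta,\,\mu-\delta}&\text{if $\la$ has $N$ parts,}\\
0&\text{otherwise.}
\end{cases}$$
Up to zeros, the column labeled by $\mu$ is thus the column labeled by
$\mu-\delta$ in the decomposition matrix of $\Sym_{n-N(N+1)/2}$.
\end{enumerate}
\end{theorem}

Among the columns whose label has at most $N$ parts, the proportion not covered
by~(ii) is at most $N(N+1)/2p$. We do not determine those columns, for which we
only obtain~(i).

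Theorem~\ref{thm:main} is deduced from a formula for the characters of all the
typical simple supermodules of the queer supergroup $Q(N)$ over $k$
(Theorem~\ref{thm:queer}). Over $\C$, comparisons of this kind between
$\mathfrak q(N)$ and $\mathfrak{gl}_N$ are due to Frisk~\cite{Frisk}, Frisk and
Mazorchuk~\cite{FM} (who call our condition \emph{strong} typicality), and
Brundan and Davidson~\cite{BD}. Their methods rely on infinitesimal characters
or on categorical actions of finite type. We proceed instead by deformation.

In Section~\ref{sec:deform}, we place the category of $Q(N)$-supermodules in a
one-parameter family, another member of which is the category of equivariant
modules over a Clifford algebra. We show that typical simple objects can be
moved along this family (Theorem~\ref{thm:transport}). The tool for this is
Higman's criterion, applied to a version of Gorelik's ghost element~\cite{Go1,
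Go2}. In Section~\ref{sec:typical}, we compare the two members of the family and
prove Theorem~\ref{thm:main}.

Section~\ref{sec:remarks} contains some consequences. For $p\geq5$, the
decomposition matrix of every symmetric group is a submatrix of a spin
decomposition matrix. For fixed $N$ and large $p$, the typical columns are given
by Kazhdan--Lusztig polynomials. However, the condition $n<p^2$ does not suffice
for this, so the analogue of James's conjecture fails for these columns.

\section{Background}
\label{sec:background}

Let $N\geq1$. We write $G=\GL_N$, and $\g$ for its Lie algebra, with matrix
units $e_{ij}$. Weights are elements of $\Z^N$, and characters are Laurent
polynomials in $x_1,\ldots,x_N$. For $\alpha$ dominant, let $L_0(\alpha)$ be the
simple $G$-module over $k$ with highest weight $\alpha$, and $s_\alpha$ be the
Weyl character. Thus
$$s_\alpha=\sum_\beta d_{\alpha\beta}\ch L_0(\beta).$$
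For partitions of $m$ with at most $N$ parts, $d_{\alpha\beta}$ does not depend
on $N$. It vanishes unless $\alpha$ dominates $\beta$, and $d_{\beta\beta}=1$.
If $\beta$ is $p$-restricted, then $d_{\alpha\beta}$ is the multiplicity of a
simple $k\Sym_m$-module $D_\beta$ in the Specht module $S^\alpha$;
see~\cite[Chap.\,6]{Green}.

We have $s_\delta=x^\delta\prod_{i<j}(1+x_j/x_i)$. If $\la$ is a bar partition
with exactly $N$ parts, then the definition of Schur's $P$-function as a
symmetrized sum (see~\cite[III.2 and III.8]{Mac}) gives
\begin{equation}
\label{eq:schurP}
P_\la(x_1,\ldots,x_N)=s_\delta\,s_{\la-\delta}.
\end{equation}

Let $\bar\g=\{\bar x\,|\,x\in\g\}$ be a second copy of the adjoint
representation. A supermodule for $Q(N)$ amounts to a $\Z/2$-graded rational
$G$-module with a $G$-equivariant action of $\bar\g$ by odd operators, such that
$\bar x\bar y+\bar y\bar x$ acts as the element $x\circ y=xy+yx$ of $\g$;
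see~\cite{BK2, Mas}.

Up to parity change, the simple supermodules $L(\mu)$ over $k$ are classified by
their highest weights $\mu$. These are the dominant weights for which
$\mu_i=\mu_{i+1}$ implies that $p$ divides $\mu_i$; see~\cite{BK2}. In
particular, a typical highest weight is strictly decreasing. Over $\C$, each bar
partition $\la$ with $\ell(\la)\leq N$ parts labels a simple supermodule
$L_\C(\la)$, with character $2^{\lceil\ell(\la)/2\rceil}P_\la$;
see~\cite[Chap.\,3]{CW}.

Write $h(\mu)$ for the number of parts of $\mu$ prime to $p$. Set $e(j)=1$ if
$n$ is odd and $j$ is even, and $e(j)=0$ otherwise. We use the labeling of the
$D(\mu)$ which comes from Sergeev duality.

\begin{theorem}[Brundan--Kleshchev {\cite[\S\S 6--10]{BK1}}]
\label{thm:BK}
Let $\la$ be a bar partition of $n$, and $\mu$ be a restricted $p$-strict
partition of $n$ with at most $N$ parts. Let $c_{\la\mu}$ be the multiplicity of
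$L(\mu)$ in a reduction modulo $p$ of $L_\C(\la)$ if $\ell(\la)\leq N$, and $0$
otherwise. Then
$$[S(\la):D(\mu)]=2^{e(\ell(\la))-e(h(\mu))}\,c_{\la\mu}.$$
\end{theorem}

We will also need the following property of the Lie superalgebra
$\mathfrak q(N)=\g\oplus\bar\g$.

\begin{theorem}[Sergeev~\cite{Ser}; see {\cite[\S 2.3]{CW}}]
\label{thm:sergeev}
Over $\C$, an even central element of the enveloping algebra of $\mathfrak q(N)$
acts on highest weight vectors of weight $\la$ by a symmetric polynomial in
$\la_1,\ldots,\la_N$. The value of this polynomial at
$(s,-s,\la_3,\ldots,\la_N)$ does not depend on $s$.
\end{theorem}

\section{Some deformations}
\label{sec:deform}

Let $R$ be a commutative $\Z[\frac12]$-algebra and $a,b\in R$. Let $U=U_R(a,b)$
be the superalgebra generated by $U_0=U(\g_R)$, which is even, and by
$\bar\g_R$, which is odd, with the relations
\begin{equation}
\label{eq:rel}
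x\bar y-\bar yx=\overline{[x,y]},\qquad
\bar x\bar y+\bar y\bar x=a\,(x\circ y)+2b\tr(xy).
\end{equation}
It is obtained from the enveloping algebra of a Lie superalgebra by setting a
central element equal to $1$, and $G$ acts on it by automorphisms.

The Poincar\'e--Birkhoff--Witt theorem holds for $U$. Indeed, over
$\Z[\frac12][a,b]$, the ordered monomials span $U$ and are independent over the
field of fractions; the general case follows by base change. Thus, the ordered
products $u_I$ of distinct elements $\bar e_{ij}$, indexed by the sets $I$ of
matrix units, form a basis of $U$ as a left, and as a right, $U_0$-module.

Let $\pi:U\to U_0$ be the coefficient of the product of all the $\bar e_{ij}$.
Since $G$ acts trivially on $\Lambda^{N^2}\g$, the map $\pi$ is a
$G$-equivariant homomorphism of $U_0$-bimodules. If $I^c$ is the complement of
$I$, then $\pi(u_{I^c}u_J)$ is zero when $|J|\leq|I|$ and $J\neq I$, and is
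$\pm1$ when $J=I$. The matrix of these elements is therefore invertible, and
there are unique $v_I\in U$ with $\pi(v_Iu_J)=\delta_{IJ}$.

It follows that $u\otimes v\mapsto u\,\pi(v\,\cdot)$ is an isomorphism of
$U$-bimodules from $U\otimes_{U_0}U$ onto the endomorphisms of the right
$U_0$-module $U$. It sends $\sum_Iu_I\otimes v_I$ to the identity. Hence this
sum is $G$-invariant, commutes with $U$, and does not depend on the basis $(u_I)$
once $\pi$ is fixed.

Let $\sigma$ be the automorphism of $U$ which fixes $U_0$ and multiplies
$\bar\g$ by $(-1)^{N+1}$. We set
$$C=\sum_I\sigma(u_I)\otimes v_I\in U\otimes_{U_0}U,\qquad
T=\sum_I\sigma(u_I)v_I\in U.$$
Both are $G$-invariant, have the parity of $N$, and commute with base change.
For all $u\in U$, we have
\begin{equation}
\label{eq:twisted}
\sigma(u)C=Cu\qquad\text{and}\qquad\sigma(u)T=Tu.
\end{equation}
In particular, $T^2$ is even and central. For $\mathfrak q(N)$ over $\C$, the
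next result is essentially contained in~\cite{Go2}. We prove it because we need
the constant.

\begin{proposition}
\label{prop:ghost}
There is a unit $c$ of $\Z[\frac12]$ with the following property. Let $v$ be an
element of a $U$-module such that $e_{ij}v=\bar e_{ij}v=0$ for all $i<j$ and
$e_{ii}v=\la_iv$ for all $i$. Set $z_i=a\la_i+b$. Then
$$T^2v=c\,\prod_iz_i\prod_{i<j}(z_i+z_j)^2\;v.$$
\end{proposition}

\begin{proof}
It suffices to compute the Harish-Chandra projection of $T^2$ when
$R=\Z[\frac12][a,b]$. This projection is multiplicative on elements of weight
zero, and takes its values in the subalgebra generated by the $e_{ii}$ and
$\bar e_{ii}$. Writing $\la_i$ for $e_{ii}$, that subalgebra is the Clifford
algebra over $R[\la_1,\ldots,\la_N]$ whose generators $\bar e_{ii}$ anticommute
and have squares $z_i$.

The projection $T_0$ of $T$ has the parity of $N$, and
$\bar e_{ii}T_0=(-1)^{N+1}T_0\bar e_{ii}$ by~(\ref{eq:twisted}). A monomial of
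that parity satisfies this relation when it involves $\bar e_{ii}$, and the
opposite one when it does not. Hence $T_0=f\,\bar e_{11}\cdots\bar e_{NN}$ for
some polynomial $f$, and the projection of $T^2$ is
$\tau=\pm f^2z_1\cdots z_N$.

Suppose first that $(a,b)=(1,0)$, so that $U$ is the enveloping algebra of
$\mathfrak q(N)$. Filter $U$ by putting $\g$ in degree $2$ and $\bar\g$ in degree
$1$. Then $\pi(u_{I^c}u_J)$ has degree at most $|J|-|I|$, and so has the $(I,J)$
entry of the inverse matrix. Thus $v_I$ has degree at most $N^2-|I|$, and $T$ has
degree at most $N^2$. This gives $\deg f\leq N(N-1)/2$.

By Theorem~\ref{thm:sergeev}, $\tau(s,-s,\la_3,\ldots,\la_N)$ is equal to its
value at $s=0$, which is $0$. By symmetry, each $\la_i+\la_j$ with $i<j$ divides
$\tau$, whence divides $f$. Comparing degrees, we get
$\tau=c\prod_i\la_i\prod_{i<j}(\la_i+\la_j)^2$ for some rational number $c$.

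Now take $a,b\in\C$ with $a\neq0$. The elements $x+(b/a)\tr(x)$ and
$a^{-1/2}\bar x$ of $U_\C(a,b)$ satisfy the relations of $U_\C(1,0)$, and the
ghost element which they define is $a^{-N^2/2}T$. This gives the formula for
such $a$ and $b$, and therefore identically. Its specialization at $(a,b)=(0,1)$
shows that $c\in\Z[\frac12]$.

It remains to see that $c$ is non-zero in $k$, the odd prime $p$ being
arbitrary. Take $R=k$ and $(a,b)=(0,1)$. Then $\bar\g$ generates the Clifford
algebra of the trace form, which is non-degenerate. Choose an orthonormal basis,
write $\epsilon_J$ for the ordered products of its elements, and $\omega$ for the
product of all of them. Up to a non-zero scalar, $\pi$ is the coefficient of
$\omega$, and the basis dual to $(\epsilon_J)$ is $(\omega\epsilon_J^{-1})$.
Since $\sigma(\epsilon_J)\omega=\omega\epsilon_J$, the element $T$ is a non-zero
multiple of
$$\sum_J\sigma(\epsilon_J)\,\omega\,\epsilon_J^{-1}=2^{N^2}\omega .$$
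Thus $T^2$ is a non-zero scalar, as required.
\end{proof}

From now on, $R$ is a $k[t]$-algebra and $(a,b)=(1-t,t)$. Let $\mathcal C_R$ be
the category of $\Z/2$-graded rational $G_R$-modules, finitely generated over
$R$, with a $G$-equivariant graded action of $U$ in which $\g$ acts by the
differential of the action of $G$. Morphisms are even. For $t_0\in k$, we write
$\mathcal C(t_0)$ for this category when $R=k[t]/(t-t_0)$. Thus, $\mathcal C(0)$
is the category of finite-dimensional $Q(N)$-supermodules.

For $\la\in\Z^N$, let $\tau_t(\la)\in k[t]$ be the scalar given in
Proposition~\ref{prop:ghost}. Then
\begin{equation}
\label{eq:ends}
\tau_1(\la)\neq0\ \text{ for all }\la,\qquad
\tau_0(\la)\neq0\ \text{ if and only if $\la$ is typical.}
\end{equation}
A simple object of $\mathcal C(t_0)$ is generated by any of its non-zero weight
spaces. Hence, if $\la$ is a maximal weight of such an object, then $T^2$ acts on
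it as $\tau_{t_0}(\la)$.

If $M$ is a finite-dimensional graded $G$-module over $k$, we define
$$\Ind_R(M)=U\otimes_{U_0}(R\otimes M),$$
with $G$ acting diagonally. This is an object of $\mathcal C_R$, free over $R$.
A morphism from it to an object $X$ is the same as an even $G$-homomorphism from
$M$ to $X$.

\begin{lemma}
\label{lem:higman}
If $T^2$ acts invertibly on $M\in\mathcal C(t_0)$, then $M$ is a direct summand
of $\Ind_k(M)$.
\end{lemma}

\begin{proof}
Define $j:M\to\Ind_k(M)$ by $j(v)=\sum_I\sigma(u_I)\otimes v_ITv$. This map is
even and $G$-equivariant. By~(\ref{eq:twisted}), we have
$CTu=C\sigma(u)T=uCT$ for all $u\in U$, so $j$ is $U$-linear. Its composite with
the multiplication map $\Ind_k(M)\to M$ is $T^2$.
\end{proof}

The next lemma would follow from antisymmetrization in characteristic zero. In
characteristic $p$, it needs an argument.

\begin{lemma}
\label{lem:constant}
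As a graded $G_R$-module, $\Ind_R(M)$ is isomorphic to
$R\otimes\Lambda\g\otimes M$, compatibly with base change. Consequently,
$\mathcal E=\End(\Ind_{k[t]}(M))$ is a free $k[t]$-module of finite rank, and
$\End(\Ind_R(M))=R\otimes_{k[t]}\mathcal E$ for all $R$.
\end{lemma}

\begin{proof}
For $x\in\g$, write $x'$, $x''$, $x^+$ and $x^-$ for the elements of
$\mathfrak{gl}(N|N)$ having $x$ as their upper left, lower right, upper right and
lower left block respectively. Adjoin a central element $\mathbf 1$, and keep all
the usual brackets except that
$$[x^+,y^-]=a\,\big((xy)'+(yx)''\big)+b\tr(xy)\,\mathbf 1 .$$
The right-hand side is equivariant for the even part. The Jacobi identities for
three odd elements are those of $\mathfrak{gl}(N|N)$, multiplied by $a$. We thus
have a Lie superalgebra $\mathfrak G$ over $R$, on which $G$ acts by simultaneous
conjugation.

Let $x'$ act on $R\otimes M$ as $x$, let $\mathbf 1$ act as $1$, and let $x''$
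and $x^+$ act as $0$. The $\mathfrak G$-module induced from this one is
$X=R\otimes\Lambda\g\otimes M$, the exterior algebra being generated by the
$x^-$. The group $G$ acts diagonally on $X$, with differential
$x\mapsto x'+x''$.

The operators $x'+x''$ and $x^++x^-$ satisfy~(\ref{eq:rel}), so that
$X\in\mathcal C_R$. The inclusion of $M$ in $X$ gives a morphism
$\Ind_R(M)\to X$. It sends $u_I\otimes v$ to the corresponding exterior monomial
tensored with $v$, plus terms of lower exterior degree. It is therefore an
isomorphism. Finally, $\End(\Ind_R(M))$ is the even part of
$R\otimes\Hom_G(M,\Lambda\g\otimes M)$.
\end{proof}

\begin{theorem}
\label{thm:transport}
Let $t_0,t_1\in k$. Let $M$ be a simple object of $\mathcal C(t_0)$ with a
maximal weight $\la$ such that $\tau_{t_0}(\la)\neq0$. Then there is an object
$M'$ of $\mathcal C(t_1)$ with $\ch M'=\ch M$, on which $T^2$ acts as
$\tau_{t_1}(\la)$.
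\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:higman} and~\ref{lem:constant}, $M$ is the image of an
idempotent of $\mathcal E/(t-t_0)\mathcal E$. Since $\mathcal E$ is finite over
$k[t]$, this idempotent lifts over the henselization of $k[t]$ at $t_0$. Hence
there is a finite extension $K$ of $k(t)$, with a discrete valuation ring
$R_0\subset K$ lying above $t_0$, such that it lifts to
$R_0\otimes_{k[t]}\mathcal E$. The image $X_0$ of the lift is an object of
$\mathcal C_{R_0}$, free over $R_0$, whose reduction is $M$.

Since $M$ and $X_0$ have the same weights, $\la$ is a maximal weight of $X_0$. By
Proposition~\ref{prop:ghost}, the kernel of $T^2-\tau_t(\la)$ on $X_0$ contains
the $\la$-weight space. This kernel is a subobject, and a direct summand as an
$R_0$-module, so its reduction is a non-zero subobject of $M$. As $M$ is simple,
the kernel is the whole of $X_0$.

Now choose a discrete valuation ring $R_1$ of $K$ above $t_1$; its residue field
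is $k$. Inside $\Ind_K(M)$, set
$$X_1=(K\otimes X_0)\cap\Ind_{R_1}(M).$$
This is an object of $\mathcal C_{R_1}$ and a lattice in $K\otimes X_0$. Its
weight spaces have the same ranks as those of $X_0$, and $T^2$ acts on it as
$\tau_t(\la)$. We take for $M'$ the reduction of $X_1$.
\end{proof}

\section{Typical supermodules and decomposition numbers for the covering groups}
\label{sec:typical}

We first describe $\mathcal C(1)$. Its objects are the $G$-equivariant graded
modules over the Clifford algebra $\Cl$ of the trace form on $\g$. The character
of the spinors, computed below, is classical.

\begin{lemma}
\label{lem:clifford}
There is an object $S$ of $\mathcal C(1)$ with
$\ch S=2^{\lceil N/2\rceil}s_\delta$, such that every object of $\mathcal C(1)$
has the form $S\otimes M$ for some graded $G$-module $M$, and such that
$S\otimes L_0(\alpha)$ is simple for all dominant $\alpha$.
\end{lemma}

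\begin{proof}
Let $S$ be a simple graded $\Cl$-module. The element $\omega$ from the proof of
Proposition~\ref{prop:ghost} is $G$-invariant. Every central extension of $G$ by
the multiplicative group splits, so every projective representation of $G$ lifts
to a linear one.

If $N$ is even, then $\Cl=\End_k(S)$. The action of $G$ on $\Cl$ thus comes from
an action on $S$. This preserves the grading, whose components are the
eigenspaces of $\omega$. If $N$ is odd, then $\Cl_{\bar0}=\End_k(S_{\bar0})$, so
that $G$ acts on $S_{\bar0}$. In this case $\Cl=\Cl_{\bar0}\otimes k[\omega]$ and
$S=S_{\bar0}\otimes k[\omega]$, and any graded $\Cl$-module is recovered from its
even part in the same way. In both cases $S\in\mathcal C(1)$, and the last two
assertions follow from Morita theory for a matrix algebra.

The subspace of $S$ killed by all $\bar e_{ij}$ with $i<j$ is a simple graded
module over the Clifford algebra of the diagonal matrices. It therefore has
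dimension $2^{\lceil N/2\rceil}$ and a single weight $\eta$. It generates $S$
freely over the exterior algebra on the $\bar e_{ji}$ with $i<j$. Hence
$$\ch S=2^{\lceil N/2\rceil}x^\eta\prod_{i<j}(1+x_j/x_i).$$
Since this is symmetric, $x^{\eta-\delta}$ is a power of $x_1\cdots x_N$. After
tensoring $S$ with a power of the determinant, we may assume that $\eta=\delta$.
\end{proof}

\begin{theorem}
\label{thm:queer}
Let $\la\in\Z^N$ be strictly decreasing. There is a $Q(N)$-supermodule $K(\la)$
over $k$ with
$$\ch K(\la)=2^{\lceil N/2\rceil}\,s_\delta\,\ch L_0(\la-\delta).$$
If $\la$ is not typical, then no composition factor of $K(\la)$ has a typical
highest weight. If $\la$ is typical, then $K(\la)$ is simple, so that
$$\ch L(\la)=2^{\lceil N/2\rceil}\,s_\delta\,\ch L_0(\la-\delta).$$
\end{theorem}

\begin{proof}
The object $S\otimes L_0(\la-\delta)$ of $\mathcal C(1)$ is simple, with highest
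weight $\la$. By~(\ref{eq:ends}), we can apply Theorem~\ref{thm:transport} to it
with $(t_0,t_1)=(1,0)$. We obtain a supermodule $K(\la)$ with the required
character, on which $T^2$ acts as $\tau_0(\la)$. If $\la$ is not typical, this
scalar is zero, whereas $T^2$ acts invertibly on $L(\mu)$ for $\mu$ typical. This
proves the second assertion.

Suppose that $\la$ is typical. We can then apply Theorem~\ref{thm:transport} to
$L(\la)$, with $(t_0,t_1)=(0,1)$. By Lemma~\ref{lem:clifford}, we get
$\ch L(\la)=\ch S\cdot\ch M$ for some $G$-module $M$. Comparing the
lexicographically highest terms, we see that $\la-\delta$ is the highest weight
of $M$. Thus $L_0(\la-\delta)$ is a composition factor of $M$, and
$$\dim L(\la)\geq\dim S\cdot\dim L_0(\la-\delta)=\dim K(\la).$$
On the other hand, $\la$ is the highest weight of $K(\la)$, so $L(\la)$ is one of
its composition factors. The result follows.
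\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $m=n-N(N+1)/2$. The map $\nu\mapsto\nu-\delta$ is a bijection from the bar
partitions of $n$ with $N$ parts onto the partitions of $m$ with at most $N$
parts. If $\la$ is one of the former, then~(\ref{eq:schurP}) and
Theorem~\ref{thm:queer} give
$$\ch L_\C(\la)=2^{\lceil N/2\rceil}s_\delta\,s_{\la-\delta}
=\sum_\nu d_{\la-\delta,\,\nu-\delta}\ch K(\nu).$$
The characters of the $L(\mu)$ are linearly independent. By
Theorem~\ref{thm:BK}, the formula in~(i) therefore holds with
$$a_{\nu\mu}=2^{e(N)-e(h(\mu))}\,[K(\nu):L(\mu)].$$
These numbers are non-negative, and $a_{\mu\mu}>0$ when $\mu$ is a bar partition.
They are integers because the $[S(\la):D(\mu)]$ are, and because the square
matrix $(d_{\la-\delta,\,\nu-\delta})$ is unitriangular. This proves~(i).

Now let $\mu$ be typical. Then $\mu$ is a bar partition and $h(\mu)=N$. By
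Theorem~\ref{thm:queer}, $a_{\nu\mu}$ is $1$ if $\nu=\mu$, and $0$ otherwise.
This gives~(ii) when $\ell(\la)=N$. If $\ell(\la)>N$, then $c_{\la\mu}=0$ by
definition.

Suppose that $\ell(\la)<N$. Then $\la_N=0$, so $T^2$ annihilates $L_\C(\la)$ by
Proposition~\ref{prop:ghost}. As $T$ is defined over $\Z[\frac12]$, the element
$T^2$ also annihilates any reduction modulo $p$ of $L_\C(\la)$. Since it acts
invertibly on $L(\mu)$, we again have $c_{\la\mu}=0$.

Finally, $\mu-\delta$ is $p$-restricted because $\mu$ is restricted. Any
partition which dominates it has at most $N$ parts. Hence the whole column of
$D_{\mu-\delta}$ is accounted for.
\end{proof}

\section{Some further remarks}
\label{sec:remarks}

Let $\la$ and $\mu$ have $N$ parts, with $\mu$ typical. If $n-N$ is even, then
$S(\la)$ and $D(\mu)$ are irreducible for $\tSym_n$, and
Theorem~\ref{thm:main}(ii) gives decomposition numbers of $\tSym_n$ in the usual
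sense. If $n-N$ is odd, then each restricts to $\tAlt_n$ as twice an irreducible
module, and we obtain decomposition numbers of $\tAlt_n$. By the linkage
principle for $G$, a non-zero entry only occurs when the parts of $\la$ and $\mu$
have the same residues modulo $p$. The typical columns are thus supported on the
basic set of~\cite{BG}.

For example, take $p=5$ and $\mu=(6,2)$. The column of $\Sym_5$ labeled by
$(4,1)$ has a $1$ in the rows $(5)$ and $(4,1)$, and zeros elsewhere. So
$S(7,1)+S(6,2)$ is the character of a projective indecomposable module of
$\tSym_8$, in agreement with~\cite{Muller}. Some hypothesis on $\mu$ is needed,
since $D(2,1)$ occurs in $S(3)$ when $p=3$.

A restricted $p$-strict partition with at most $N$ parts is determined by the
residues of $\mu_1,\ldots,\mu_N$, and these can be arbitrary. There are thus
$p^N$ such partitions, and each of the $N(N+1)/2$ conditions for typicality
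excludes $p^{N-1}$ of them. This is the estimate given in the introduction.

\smallskip

We next show that the spin decomposition problem contains the classical one. The
presence of Schur algebras in spin blocks can also be seen in~\cite{Kl}.

\begin{corollary}
\label{cor:contain}
Let $p\geq5$ and $w\geq1$. The matrix $(d_{\alpha\beta})$ indexed by the
partitions of $w$, and in particular the decomposition matrix of $\Sym_w$, is a
submatrix of the spin decomposition matrix of some $\tSym_n$.
\end{corollary}

\begin{proof}
Take a $p$-core with an abacus display in which the first runner has at least $w$
beads, and each further runner has at least $w$ more beads than the previous one.
For $\alpha$ a partition of $w$, let $\hat\alpha$ be the partition with this core
whose quotient is $\alpha$ on the penultimate runner, and is empty elsewhere. By
Turner's formula for the decomposition numbers of RoCK
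blocks~\cite[Thm\,132]{Turner}, the matrix $(d_{\hat\alpha\hat\beta})$ is, up to
relabeling, the matrix $(d_{\alpha\beta})$.

Let $y$ be the largest position occupied by a bead of the first $p-2$ runners.
The beads in positions at most $y+2$ do not depend on $\alpha$. Discard those in
positions at most $y$, and subtract $y$ from the positions of the $N$ others.
This gives a bar partition $\la(\alpha)$ with $N$ parts. All its parts are
congruent to $1$ or $2$, so it is typical, as $p\geq5$. It is restricted, because
its smallest part is $1$, and the last runner has no gap and extends beyond all
the other beads.

Now $\la(\alpha)-\delta$ is obtained from $\hat\alpha$ by deleting some last rows
and subtracting a constant from the other ones, and neither the deleted rows nor
the constant depend on $\alpha$. These operations preserve decomposition
numbers, by row removal (see~\cite[\S4.2]{Donkin}) and by tensoring with a power
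of the determinant. We conclude by Theorem~\ref{thm:main}(ii).
\end{proof}

Let $d^0_{\alpha\beta}$ be the analogue of $d_{\alpha\beta}$ for the quantum
general linear group over $\C$ at a primitive $p$-th root of unity. These numbers
are values of affine Kazhdan--Lusztig polynomials, and the columns with $\beta$
$p$-restricted form the decomposition matrix of the corresponding Hecke algebra.
\emph{Lusztig's formula} for $\GL_r$ states that the simple modules with
restricted highest weight have the same characters over $k$ as in the quantum
case.

\begin{corollary}
\label{cor:james}
Consider the equality
\begin{equation}
\label{eq:james}
[S(\la):D(\mu)]=d^0_{\la-\delta,\,\mu-\delta},
\end{equation}
where $\la$ and $\mu$ are bar partitions of $n$ with $N$ parts, and $\mu$ is
typical and restricted.
\begin{enumerate}[(i)]
\item For fixed $N$ and $p$ large enough, (\ref{eq:james}) holds for all $n$,
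$\la$ and $\mu$.
\item There are infinitely many primes $p$ for which (\ref{eq:james}) fails for
some $\la$ and $\mu$ with $n=O(p\log^2p)$. In particular, it can fail when
$n<p^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) As $\mu$ is restricted, $m=|\mu-\delta|$ is less than $pN(N+1)/2$. Write any
partition of $m$ with at most $N$ parts as $\beta_0+p\beta_1$, with $\beta_0$
$p$-restricted. For $p$ large, we have $|\beta_1|<p$, so that
$\ch L_0(\beta_1)=s_{\beta_1}$, and Lusztig's formula holds for $\GL_N$
by~\cite{AJS}. The tensor product theorems of Steinberg and Lusztig then give
$d_{\alpha\beta}=d^0_{\alpha\beta}$ in degree $m$. Now apply
Theorem~\ref{thm:main}(ii).

(ii) By~\cite{Wil} and its appendix, there is a constant $\kappa>1$ such that,
for infinitely many $r$, Lusztig's formula for $\GL_r$ fails at some prime
$p>\kappa^r$. Take such $r$ and $p$, with $r$ large.

Let $\rho$ be the half sum of the positive roots of $\GL_r$, and $w_0$ be the
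longest element of $\Sym_r$. For $p\geq2r-2$, Lusztig's formula holds provided
that, for each restricted weight $\nu$ linked to $0$, the indecomposable tilting
module with highest weight $\gamma=2(p-1)\rho+w_0\nu$ has the same character as
its quantum analogue; see~\cite{And}. Choose $\gamma$ for which this is not so.
After adding a multiple of $(p,\ldots,p)$, we may assume that $0\leq\gamma_r<p$.
Then $\gamma$ is a partition with distinct parts and empty $p$-core, and
$\gamma_1<2rp$. Let $m=|\gamma|$.

The multiplicity of $s_\alpha$ in the character of this tilting module is
$[S^\alpha:D^\gamma]$, where $D^\gamma$ is the simple $k\Sym_m$-module in James's
labeling. The same holds for the quantum group and the Hecke algebra;
see~\cite[Chap.\,4]{Donkin}. The column of $D^\gamma$ thus differs from the column
labeled by $\gamma$ for the Hecke algebra. Since $\gamma$ is its most dominant
row, it differs from every column for the Hecke algebra. Writing
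$D^\gamma=D_\beta$, we get $d_{\alpha\beta}\neq d^0_{\alpha\beta}$ for some
$\alpha$ dominating $\beta$.

Set $N=2r(r+1)$, and note that $p>2N$. We claim that $\beta$ has fewer than $N$
parts. As $S^\beta$ and $S^\gamma$ have a common composition factor, the
eigenvalues of the Jucys--Murphy elements show that some standard tableaux of
shapes $\beta$ and $\gamma$ have the same residue sequence. If $\beta$ had at
least $N$ parts, its first column would provide entries $i_1<\cdots<i_N$ with
residues $0,-1,\ldots,1-N$. In the tableau of shape $\gamma$, some row would
contain $2r+2$ of them. If $i_u<i_v$ lie in that row, then their columns differ
by a positive integer congruent to $u-v$, hence by at least $p-(v-u)$. Adding up,
we would get $\gamma_1\geq(2r+1)p-N>2rp$, a contradiction.

We can thus form $\mu=\beta+\delta$ and $\la=\alpha+\delta$, with $N$ parts, and
$\mu$ is restricted. Since $\beta$ has empty $p$-core, the residues of the parts
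of $\mu$ are $1,\ldots,N$, so $\mu$ is typical. By Theorem~\ref{thm:main}(ii),
the equality~(\ref{eq:james}) fails. Finally, $n\leq2r^2p+N^2$ and
$r=O(\log p)$.
\end{proof}

For typical labels, Theorem~\ref{thm:main} turns Olsson's Principle into an
equality of decomposition numbers. In particular, the description of the
$d_{\alpha\beta}$ by $p$-Kazhdan--Lusztig polynomials (see~\cite{RW}) applies to
the typical spin columns in every odd characteristic. For the other labels, the
entries between partitions with the same number of parts are reduced to the
multiplicities $[K(\nu):L(\mu)]$, with $\nu$ and $\mu$ both non-typical. These,
and the entries for which $\la$ has fewer parts than $\mu$, remain to be
determined.

\end{document}
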